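\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\im}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\tm}{\mathtt m}
\newcommand{\tv}{\mathtt v}
\newcommand{\tk}{\mathtt k}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
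\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title{Full long-wave instability\\ of Crapper waves of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Crapper's periodic capillary waves on deep water, with no restriction on the amplitude, and prove that all of them are Benjamin--Feir unstable. For small Floquet exponent $\mu$ we determine the entire unstable spectrum. It always contains an eigenvalue with an explicit growth rate of order $\mu$. It contains a second one, with growth rate of order $\mu^{3/2}$, exactly when Crapper's parameter satisfies $A^2>2-\sqrt{11/3}$, that is, when the height exceeds about $0.406$ wavelengths. No Floquet exponent carries more than two unstable eigenvalues. The long-wave description extends, uniformly in small gravity, to the nearby capillary-gravity waves, including the overhanging ones. Nonlinear instability under subharmonic perturbations follows.
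\end{abstract}

\tableofcontents

\section{Introduction}

In 1957 Crapper \cite{Cr} wrote in closed form a family of periodic traveling waves on deep water driven by surface tension alone. The family starts at the flat surface, develops overhanging profiles, and ends with a wave that encloses a bubble in each trough. It is the classical example of large solutions of the water waves equations, and the starting point for the construction of overhanging capillary-gravity waves \cite{AAW,dB}.

The stability of these waves has been studied formally and numerically for sixty years. The modulation theory of Whitham \cite{Wh} and Lighthill \cite{Li} predicts that they suffer the long-wave instability discovered by Benjamin and Feir \cite{BF} for gravity waves. Chen and Saffman \cite{ChS} analyzed subharmonic perturbations at small amplitude, and Hogan \cite{Ho} computed co-periodic modes. Tiron and Choi \cite{TC} found numerically that the subharmonic instability continues into the strongly nonlinear regime. To our knowledge this has not been proved.

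The rigorous theory of the Benjamin--Feir instability concerns waves of small amplitude. For gravity waves it is due to Bridges--Mielke \cite{BrM} and Nguyen--Strauss \cite{NS}, and the whole spectrum near zero was obtained by Berti--Maspero--Ventura \cite{BMV1,BMV2}. With surface tension, instability was proved by Hur--Yang \cite{HY} and Sun--Wahl\'en \cite{SW}. The whole spectrum near zero was then found by Hsiao--Maspero \cite{HM} in finite depth and by Hsiao--Wang \cite{HW} in deep water. All these proofs expand around the flat surface.

In this paper we carry the method of \cite{HM} to the entire Crapper family. We prove the predicted instability at every amplitude, and we find a second long-wave instability that has no counterpart at small amplitude.

\paragraph{Long-wave instability of Crapper waves.}
We normalize the density and the surface tension to $1$ and the wavelength to $2\pi$. Crapper waves are labeled by $A\in(0,1)$. Their speed $c$ and their ratio of height to wavelength are
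\begin{equation}\label{speed}
c=\sqrt{\frac{1-A^2}{1+A^2}}\,,\qquad \frac{4A}{\pi(1-A^2)}\,.
\end{equation}
The profile overhangs for $A>\sqrt2-1$ and touches itself at $A\approx0.4547$. Beyond this value the equations still make sense in conformal variables, and our spectral results remain valid.

Let $\cL_{\mu,g}$ be the linearized operator at Floquet exponent $\mu$ and gravity $g$, defined in Section \ref{sec:setting}. An eigenvalue is \emph{unstable} if its real part is positive, and eigenvalues are counted with algebraic multiplicity. Set
\begin{equation}\label{coeff}
\sigma:=\frac{c^3\sqrt{3(1-c^4)}}{3+c^4},\qquad
\tv:=\frac{2c^5}{3+c^4},\qquad
\tm:=2(c^{-3}-c),\qquad
\tau:=4c^2-1-\frac2{c^2}=\frac{1-12A^2+3A^4}{1-A^4}.
\end{equation}
The first three numbers are positive. The last is positive for $A<A_*$ and negative for $A>A_*$, where
\[
A_*:=\big(2-\sqrt{11/3}\,\big)^{1/2}\approx0.2918 .
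\]

\begin{theorem}[Unstable eigenvalues of Crapper waves]\label{thm:main}
Let $g=0$ and $A\in(0,1)$.

{\rm(a)} There is $\mu_0=\mu_0(A)>0$ such that, for $0<\mu<\mu_0$, the operator $\cL_{\mu,0}$ has the four eigenvalues
\begin{align}
\lambda_1^\pm&=-\im\tv\mu\pm\sigma\mu+\cO(\mu^3),\label{l1}\\
\lambda_0^\pm&=\im\big(c\mu-\tm\mu^2+\cO(\mu^3)\big)\pm\mu^{3/2}(1+\cO(\mu))\sqrt{-\tau-\tm^2\mu+\cO(\mu^2)}\,,\label{l0}
\end{align}
where the remainders in \eqref{l0} are real. The rest of its spectrum is purely imaginary. Hence $\cL_{\mu,0}$ has exactly one unstable eigenvalue if $A\le A_*$, and exactly two if $A>A_*$.

{\rm(b)} For every $\mu\in(0,1)$, the operator $\cL_{\mu,0}$ is invertible and has at most two unstable eigenvalues.
\end{theorem}

We add some comments.
\begin{enumerate}
\item {\sc The Benjamin--Feir pair.} Since $\sigma>0$, every Crapper wave is unstable. The numbers $c+\tv\pm\im\sigma$ are the complex characteristic speeds of the formal theory \cite{Li,Wh}. What is new in \eqref{l1} is the proof.

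\item {\sc The second instability.} The eigenvalues $\lambda_0^\pm$ describe a long undulation of the mean surface. In the rest frame of the deep fluid its frequency satisfies $\Omega^2\approx\tau\mu^3$, so $\tau$ acts as an effective surface tension. For a small wave of amplitude $\epsilon\approx4A$ one has $\tau\approx1-\frac34\epsilon^2$, which is the tension minus the radiation stress of \cite{LHS}. For $A>A_*$ the effective tension is negative and the mean surface buckles. This happens well before the profile overhangs. We have not found this threshold in the literature. In \cite{BMV1,BMV2,HM} the corresponding pair is always purely imaginary.

\item {\sc Birth of a figure ``8''.} The expansion \eqref{l0} is uniform near $A_*$. For $A$ slightly larger than $A_*$, the pair $\lambda_0^\pm$ is off the imaginary axis for $0<\mu<\underline\mu=|\tau|\tm^{-2}(1+\cO(\tau))$ and returns to it at $\underline\mu$. Together with negative $\mu$, it traces a closed figure ``8'' tangent to the imaginary axis at the origin.

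\item {\sc Gravity.} Theorem \ref{thm:full} covers the capillary-gravity waves of \cite{AAW,dB} for small $g$. They are all Benjamin--Feir unstable, including the overhanging ones. The second instability occurs if and only if $g<-\tau\mu^2-\tm^2\mu^3+\cO(\mu^4)$. Thus gravity detaches it from the origin, and for fixed $A>A_*$ it starts at $\mu\approx\sqrt{g/|\tau|}$.

\item {\sc Scope.} Corollary \ref{cor:nl} gives nonlinear instability under perturbations of period $2\pi N$, for all large $N$. When $\mu$ is not small we prove only the upper bound (b). All perturbations are two-dimensional.
\end{enumerate}

We end with some related work. Small-amplitude results now include Wilton ripples \cite{HMPS} and three-dimensional perturbations \cite{BMR}. At large amplitude, Lin \cite{Lin} proved the instability of certain solitary gravity waves under numerically supported hypotheses on the branch. For steep gravity Stokes waves, \cite{DP,DMP} derive normal forms at bifurcation points that are located numerically. Our results need no hypothesis of this kind.

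\section{The full long-wave spectrum of Crapper waves}\label{sec:setting}

We write $\T=\R/2\pi\Z$ and $D=-\im\partial_u$. The mean of $f$ over $\T$ is $\av f$, and $(f_1,f_2)=\av{f_1\overline{f_2}}$, summed over components for vectors.

\paragraph{The equations.}
In a frame moving to the right with speed $c$, the velocity potential $\Phi$ is harmonic in the fluid and $\nabla\Phi\to(-c,0)$ at infinite depth. The free surface moves with normal velocity $\partial_n\Phi$, and on it
\begin{equation}\label{bern}
\Phi_t+\tfrac12|\nabla\Phi|^2+gY-\varkappa=\tfrac12c^2+\beta .
\end{equation}
Here $Y$ is the height, $\varkappa$ is the curvature (positive at the troughs), and $\beta$ is a constant.

\paragraph{Steady waves.}
A steady wave is described by a conformal map $z(u+\im v)$, $v\le0$, such that $z-u-\im v$ is bounded and $2\pi$-periodic, and $\Phi=-cu$. On $v=0$ we write
\[
z_u=\rho e^{\im\theta},\qquad \rho=e^{\ell},\qquad \av\ell=\av\theta=0,\qquad \theta'=-|D|\ell,\qquad \varkappa=\theta'/\rho .
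\]
Then \eqref{bern} becomes
\begin{equation}\label{steady}
|D|\ell-c^2\sinh\ell+e^\ell(gY-\beta)=0,\qquad Y'=e^\ell\sin\theta,\quad\av Y=0 .
\end{equation}
The Crapper wave has $g=\beta=0$, the speed \eqref{speed}, and
\begin{equation}\label{crapper}
\overline{z_u}=\zeta^2,\qquad \zeta:=\frac{1+s}{1-s},\qquad s:=Ae^{\im u},\qquad \rho=\zeta\bar\zeta .
\end{equation}
We shall use the elementary identities
\begin{equation}\label{ids}
D\zeta=\tfrac12(\zeta^2-1),\qquad \zeta+\bar\zeta=c^2(1+\rho),\qquad \tanh\frac\ell2=\frac{2A\cos u}{1+A^2}.
\end{equation}
The first two give $|D|\ell=\frac12(\zeta+\bar\zeta)(1-\rho^{-1})=c^2\sinh\ell$, which is \eqref{steady}. The third gives $(\ell')^2=2(1+\cosh\ell)-c^4(1+\cosh\ell)^2$, and so
\begin{equation}\label{ell2}
\theta'=-c^2\sinh\ell,\qquad \ell''=\sinh\ell\,(1-c^4-c^4\cosh\ell).
\end{equation}

From now on $\cI\subset(0,1)$ is a compact interval, and all remainders are uniform for $A\in\cI$.

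\begin{proposition}[Crapper waves with gravity]\label{prop:waves}
For $A\in\cI$ and $|g|$ small there is a solution $(\ell,\beta)$ of \eqref{steady} with the speed \eqref{speed}, which reduces to \eqref{crapper} at $g=0$. The function $\ell$ is smooth and even, and $(A,g)\mapsto(\ell,\beta)\in H^4(\T)\times\R$ is real analytic.
\end{proposition}

These waves were constructed in \cite{AAW,dB}. Appendix \ref{app:waves} contains a short proof of the version stated here.

\paragraph{Linearization.}
We describe a nearby surface as $z(u)+\im z_u(u)y(t,u)$, so that its normal displacement is $\rho y$. We write the trace of the potential on it as $-cu+\phi(t,u)$. Since $\partial_n\Phi=0$ for the steady wave, $\phi$ is also, to first order, the Eulerian perturbation of the potential.

Let $\partial_*=\rho^{-1}\partial_u$ be the arclength derivative. The steady tangential velocity is $-c/\rho$, and $\partial_n\frac12|\nabla\Phi|^2=c^2\varkappa/\rho^2$. The first variation of the curvature is $(\partial_*^2+\varkappa^2)(\rho y)$. The linearized equations are therefore
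\begin{equation}\label{lin}
\rho^2y_t=cy_u+|D|\phi,\qquad \rho^2\phi_t=c\phi_u-\cA y,
\end{equation}
where
\begin{equation}\label{defA}
\begin{gathered}
\cA y:=\rho^2\big(-\partial_*^2+c^2\rho^{-2}\varkappa-\varkappa^2+g\cos\theta\big)(\rho y)=D\rho Dy+Vy,\\
V:=-\rho\ell''+c^2\theta'-\rho(\theta')^2+g\rho^3\cos\theta .
\end{gathered}
\end{equation}
For $g=0$, formulas \eqref{ell2} give
\begin{equation}\label{V0}
V=-\rho\,(\ell''+c^4\sinh\ell\cosh\ell)=-\tfrac12(1-c^4)(\rho^2-1).
\end{equation}

\paragraph{Bloch--Floquet modes.}
We look for solutions of \eqref{lin} of the form $e^{\lambda t+\im\mu u}(y(u),\im\psi(u))$, with $f=(y,\psi)$ periodic and $\mu\in[0,1)$. Negative $\mu$ follow by complex conjugation. With $\lambda=\im\omega$ the problem reads $\cQ f=0$, where
\begin{equation}\label{pencil}
\cQ:=\cB_{\mu,g}-\omega\cW,\qquad
\cB_{\mu,g}:=\begin{bmatrix}\cA_\mu&c(D+\mu)\\ c(D+\mu)&|D+\mu|\end{bmatrix},\qquad
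\cW:=\rho^2\begin{bmatrix}0&1\\1&0\end{bmatrix},
\end{equation}
and $\cA_\mu:=(D+\mu)\rho(D+\mu)+V$. We define
\[
\cL_{\mu,g}:=\im\,\cW^{-1}\cB_{\mu,g}\quad\text{on }L^2(\T)\times L^2(\T),\quad\text{with domain }H^2(\T)\times H^1(\T).
\]
The Hermitian operators $\cB_{\mu,g}$ and $\cW$ represent the energy and the symplectic form. As in \cite{NS}, we use
\begin{equation}\label{absD}
|D+\mu|=|D|+\mu\sgn D+\mu\Pi_0,\qquad \Pi_0\psi:=\av\psi,\quad\sgn0:=0,
\end{equation}
to extend $\cQ$ analytically to complex $\mu$.

\begin{theorem}[Complete long-wave spectrum]\label{thm:full}
There are $r_0,\mu_0,g_0>0$ and a real analytic function
\begin{equation}\label{gstar}
g_*(\mu,A)=-\tau\mu^2-\tm^2\mu^3+\cO(\mu^4)
\end{equation}
such that the following holds for $A\in\cI$, $0\le g<g_0$ and $0\le\mu<\mu_0$.

{\rm(i)} The operator $\cL_{\mu,g}$ has exactly four eigenvalues in $|\lambda|<r_0$, and the rest of its spectrum is purely imaginary. For $\mu=0$ these four eigenvalues are zero.

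{\rm(ii)} For $\mu>0$, two of them are simple and satisfy
\[
\lambda_1^\pm=\mu\big(\pm\sigma-\im\tv+\cO(g+\mu^2)\big).
\]

{\rm(iii)} For $\mu>0$, the other two have nonzero real part if and only if $g<g_*(\mu,A)$. When $g\le\Gamma\mu^2$, with $\Gamma:=1+2\max_\cI|\tau|$, they are
\begin{equation}\label{l0g}
\lambda_0^\pm=\im\big(c\mu-\tm\mu^2+\cO(\mu^3)\big)\pm(1+\cO(\mu))\sqrt{\mu\,(g_*(\mu,A)-g)}\,,
\end{equation}
with real remainders.
\end{theorem}

In the next statement $w=(y,\phi)$ denotes a real solution of the nonlinear equations in the coordinates introduced above, and the norms are taken on $\R/2\pi N\Z$. We have not tried to lower the Sobolev index.

\begin{corollary}[Nonlinear instability]\label{cor:nl}
Consider a wave as in Theorem \ref{thm:full} whose surface is embedded, and an integer $N>\max(1,1/\mu_0)$. There are a smooth $2\pi N$-periodic $w_*$ and $\Lambda>0$ with the following property. For every $M>0$ there is $\varepsilon>0$ such that, if $0<\delta<\varepsilon$ and $T:=\Lambda^{-1}\log(\varepsilon/\delta)$, then any solution $w\in C([0,T];H^{16})$ with $w(0)=\delta w_*$ and $\sup_t\|w(t)\|_{H^{16}}\le M$ satisfies
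\[
\|w(T,\cdot+2\pi)-w(T,\cdot)\|_{L^2}\ge\varepsilon .
\]
\end{corollary}

Thus, within a time of order $|\log\delta|$, the solution either leaves the ball of radius $M$ or moves a fixed distance away from all $2\pi$-periodic states, and in particular from all translates of the wave.

\paragraph{Ideas and scheme of proof.}
We take from \cite{HM}, and from its predecessors \cite{BMV1,BMV2}, the following plan. One isolates the four-dimensional spectral subspace near zero with Kato's transformation. The Hamiltonian and reversible structure then eliminates many Taylor coefficients of the reduced problem. After a singular rescaling in $\mu$, one decouples the Benjamin--Feir block from the long-wave block.

In those papers the second small parameter is the amplitude, and the unperturbed operator is a Fourier multiplier. Here it is gravity, and the unperturbed operator belongs to a large wave. Two facts replace Fourier analysis. First, the energy factors through an operator that a Blaschke factor diagonalizes, which gives its kernel and Morse index for all $A$ and $\mu$ (Section \ref{sec:energy}). Second, the first-order correctors of the kernel are rational functions of $e^{\im u}$, so that the reduced problem can be computed in closed form (Section \ref{sec:matrix}). We encode this problem in a $3\times3$ Schur complement, whose determinant is the characteristic polynomial of the usual $4\times4$ matrix up to a nonvanishing factor. In Section \ref{sec:kato}, Kato's transformation shows that the energy is positive on the complementary subspace, which excludes every other instability. The decoupling is performed in Section \ref{sec:BD}.

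\section{The Energy at a Crapper Wave}\label{sec:energy}

Let $\cE:=H^1(\T)\times H^{1/2}(\T)$. As a map $\cE\to\cE^*$, the operator $\cB_{\mu,g}$ is a compact perturbation of the coercive operator $\diag(D\rho D+1,|D|+1)$, and $\cW$ is compact. Hence $\cQ$ is Fredholm of index zero, and $\cB_{\mu,g}$ has a finite Morse index $n(\cB_{\mu,g})$. Using the two rows of $\cQ$ alternately, one sees that $\cQ f\in L^2$ implies $f\in H^2\times H^1$, and that generalized eigenvectors are smooth. The next lemma is a standard fact on Hamiltonian operators.

\begin{lemma}\label{lem:count}
The spectrum of $\cL_{\mu,g}$ consists of isolated eigenvalues of finite multiplicity. At most $n(\cB_{\mu,g})+\dim\ker\cB_{\mu,g}$ of them are unstable.
\end{lemma}

\begin{proof}
Let $F$ be a finite-dimensional invariant subspace on which $S:=\cW^{-1}\cB_{\mu,g}$ has its spectrum in $\{\operatorname{Im}\omega<0\}$. The matrix $W$ of the form $\cW$ on $F$ solves $WS=S^*W$. The spectra of $S$ and $S^*$ are disjoint, so $W=0$. Hence the form $\cB_{\mu,g}$ vanishes on $F$, which bounds $\dim F$ as claimed. In particular $\cQ$ is injective, and so invertible, for some $\omega$. The analytic Fredholm theorem concludes the proof.
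\end{proof}

Set $p:=1/\overline{z_u}=\rho^{-1}e^{\im\theta}$. This function has only nonnegative frequencies and real Fourier coefficients, and $\av p=\av{\rho^2p}=1$. Define
\begin{equation}\label{basis}
f_\oplus:=\begin{bmatrix}p\\-cp\end{bmatrix},\quad
f_\ominus:=\begin{bmatrix}\bar p\\c\bar p\end{bmatrix},\qquad
f_3:=\begin{bmatrix}0\\1\end{bmatrix},\quad
f_2:=\frac{f_\oplus+f_\ominus}2,\quad
f_1:=\frac{f_\ominus-f_\oplus}2-cf_3 .
\end{equation}
The vectors $f_1$ and $f_2$ correspond to horizontal and vertical translations. Their second components have zero mean.

\begin{lemma}\label{lem:transl}
For all small $g$ we have $\cA p-c^2Dp=g\rho^2$. Consequently
\[
\cB_{0,g}f_1=\cB_{0,g}f_3=0,\qquad \cB_{0,g}f_2=(g\rho^2,0).
\]
\end{lemma}

\begin{proof}
We have $\partial_*^2e^{\im\theta}=(\im\partial_*\varkappa-\varkappa^2)e^{\im\theta}$. Differentiating the steady form of \eqref{bern} gives $\partial_*\varkappa=-c^2\rho^{-3}\ell'+g\sin\theta$. By \eqref{defA}, $\cA p=c^2(\im\ell'+\theta')p+g\rho^2=c^2Dp+g\rho^2$. Since $|D|p=Dp$, both $\cB_{0,g}f_\oplus$ and $\cB_{0,g}f_\ominus$ equal $(g\rho^2,0)$.
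\end{proof}

In the rest of this section $g=0$. Completing the square,
\begin{equation}\label{square}
(\cB_{\mu,0}f,f)=(L_\mu y,y)+\big\||D+\mu|^{1/2}\big(\psi+c\sgn(D+\mu)y\big)\big\|_{L^2}^2,\qquad L_\mu:=\cA_\mu-c^2|D+\mu| .
\end{equation}
We identify $L_\mu$ with $\cA-c^2|D|$ acting on functions with frequencies in $\mu+\Z$. Such a function splits as $y=y_++y_-$, where $y_+$ contains the frequencies $\ge0$.

\begin{lemma}[Factorization]\label{lem:fact}
As differential operators,
\begin{equation}\label{fact}
\cA-c^2D=\rho\,(D-c^2\cosh\ell)\circ\zeta^{-2}\circ D\circ\zeta^2 .
\end{equation}
Consequently $L_\mu=\rho\,\cM\,C$, where
\[
\cM:=|D|-c^2\cosh\ell,\qquad Cy:=\zeta^{-2}D(\zeta^2y_+)-\bar\zeta^{-2}D(\bar\zeta^2y_-).
\]
The operator $C$ is injective for $\mu\in(0,1)$ and has a one-dimensional kernel for $\mu=0$.
\end{lemma}

\begin{proof}
By \eqref{ell2}, $\zeta^{-2}\circ D\circ\zeta^2=D+b$ with $b=-\im\ell'+c^2\sinh\ell$. The right side of \eqref{fact} equals
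\[
\rho D^2+\rho(b-c^2\cosh\ell)D-\rho(\im b'+c^2b\cosh\ell)
=\rho D^2-(\im\rho'+c^2)D-\rho(\ell''+c^4\sinh\ell\cosh\ell),
\]
which is $\cA-c^2D$ by \eqref{V0}. The functions $\zeta^{\pm2}$ have only nonnegative frequencies, so $C$ preserves the splitting $y=y_++y_-$. Apply \eqref{fact} to $y_+$ and its complex conjugate to $y_-$ to get $L_\mu=\rho\cM C$. Finally, $Cy=0$ if and only if $y_-=0$ and $\zeta^2y_+$ is constant.
\end{proof}

The potential of $\cM$ is a Poisson kernel up to a constant. Thus $\cM$ is of the type obtained by linearizing the Benjamin--Ono equation at a traveling wave, whose explicit solvability goes back to \cite{BBSSB} in the solitary case. The nondegeneracy of Crapper waves as steady solutions is known \cite{OS}. We need it for every Floquet exponent.

\begin{lemma}\label{lem:M}
On functions with frequencies in $\mu+\Z$, the operator $\cM$ is injective if $\mu\in(0,1)$. If $\mu=0$, its kernel is spanned by $\ell'$.
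\end{lemma}

\begin{proof}
Put $a=A^2$, so that $s^2=ae^{2\im u}$. From \eqref{crapper},
\[
c^2\cosh\ell=2\mathsf P-c^2,\qquad \mathsf P:=\frac{1-a^2}{|1-s^2|^2}=\frac1{1-s^2}+\frac{\bar s^2}{1-\bar s^2}.
\]
Hence $\cM$ preserves each class of frequencies $\nu+2\Z$, $\nu\in[0,2)$. The Blaschke factor $\mathfrak b:=(e^{2\im u}-a)/(1-ae^{2\im u})$ has modulus one and satisfies $D\mathfrak b=2\mathsf P\mathfrak b$. Therefore the functions
\[
\mathfrak b\,e^{\im ku}\quad(k=\nu,\nu+2,\dots),\qquad \bar{\mathfrak b}\,e^{-\im ku}\quad(k=2-\nu,4-\nu,\dots)
\]
are orthonormal eigenfunctions of $\cM$, with eigenvalues $k+c^2>0$.

In the Hardy space of the variable $e^{2\im u}$, the multiples of $\mathfrak b$ are the functions that vanish at $a$. Their orthogonal complement is spanned by the reproducing kernel $(1-s^2)^{-1}$. So the orthogonal complement of the above eigenfunctions is spanned by
\[
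e_+:=\frac{e^{\im\nu u}}{1-s^2},\qquad e_-:=\frac{e^{\im(\nu-2)u}}{1-\bar s^2}.
\]
We compute
\[
\cM e_+=\Big(\nu+c^2-\frac2{1-\bar s^2}\Big)e_+=(\nu+c^2)e_+-\frac{2(e_++ae_-)}{1-a^2}.
\]
The same formula holds with $e_+$ and $e_-$ exchanged and $\nu$ replaced by $2-\nu$. With $d:=2a/(1-a^2)>0$, the matrix of $\cM$ on this plane is
\[
\begin{pmatrix}\nu-1-d&-d\\-d&1-\nu-d\end{pmatrix},\qquad\text{with determinant }-(\nu-1)^2 .
\]
It is singular only for $\nu=1$, and then it has rank one. The classes that occur are $\nu=\mu$ and $\nu=\mu+1$. Differentiating \eqref{steady} gives $\cM\ell'=0$.
\end{proof}

\begin{proposition}[Morse index]\label{prop:index}
Let $A\in(0,1)$. For $\mu\in(0,1)$, the operator $\cB_{\mu,0}$ is invertible and $n(\cB_{\mu,0})=2$. Moreover $n(\cB_{0,0})=1$ and $\ker\cB_{0,0}=\operatorname{span}\{f_1,f_2,f_3\}$.
\end{proposition}

\begin{proof}
By \eqref{square} it suffices to study $L_\mu$. This operator depends continuously on $A\in[0,1)$, and its Morse index is constant on any interval where the dimension of its kernel is constant. At $A=0$ it has the eigenvalues $|k+\mu|(|k+\mu|-1)$, $k\in\Z$.

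If $\mu\in(0,1)$, none of these vanishes and two are negative. For $A>0$, Lemmas \ref{lem:fact} and \ref{lem:M} show that $L_\mu$ is injective. So its index is always $2$.

If $\mu=0$ and $A>0$, the same lemmas give $\dim\ker L_0\le2$. By Lemma \ref{lem:transl} the kernel is therefore $\operatorname{span}\{p,\bar p\}$. At $A=0$ the operator $L_0$ is nonnegative with a three-dimensional kernel. So its index is at most $1$ for small $A>0$, and hence for all $A\in(0,1)$. It equals $1$ because $(L_01,1)=\av V<0$, by \eqref{V0} and $\av{\rho^2}>|\av{z_u}|^2=1$.
\end{proof}

\section{Matrix Representation near the Origin}\label{sec:matrix}

Write $\cB_0:=\cB_{0,0}$, and denote Fourier coefficients by a hat. The space
\[
\cZ:=\{(y,\psi)\in\cE:\ \hat y_0=\hat\psi_0=0,\ \hat y_1=\hat y_{-1}\}
\]
is a complement of $\operatorname{span}\{f_1,f_2,f_3\}$ for small $g$, because $\hat p_0=1$, $\hat p_{-1}=0$ and $\hat p_1=-4A+\cO(g)\neq0$. By Proposition \ref{prop:index} the form $\cB_0$ is nondegenerate on $\cZ$. Hence, for small $(\omega,\mu,g)$, there is a unique $\chi_k\in\cZ$ with $\cQ(f_k+\chi_k)\perp\cZ$. We define
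\begin{equation}\label{defQ}
\sQ_{jk}(\omega,\mu,g):=\big(\cQ(f_k+\chi_k),f_j\big),\qquad j,k=1,2,3 .
\end{equation}
This matrix is analytic in $(\omega,\mu,g,A)$. Block Gaussian elimination transforms $\cQ$, through analytic invertible factors, into the direct sum of $\sQ$ and an invertible operator. Such an equivalence preserves algebraic multiplicities \cite{GS}. Therefore
\begin{equation}\label{mult}
\text{the multiplicity of a small eigenvalue $\im\omega$ of $\cL_{\mu,g}$ is the order of $\omega$ as a zero of $\det\sQ$.}
\end{equation}

\begin{lemma}[Symmetries]\label{lem:sym}
The matrix $\sQ$ is symmetric, and it is real for real arguments. The functions $\sQ_{11}$, $\sQ_{13}$, $\sQ_{22}$ and $\sQ_{33}-\mu$ are even in $(\omega,\mu)$. The functions $\sQ_{12}$ and $\sQ_{23}$ are odd.
\end{lemma}

\begin{proof}
The functions $\rho$ and $V$ are even, so $\cQ$ has a real symmetric matrix in the Fourier basis when the parameters are real. The $f_j$ have real Fourier coefficients, and $\cZ$ is defined by real relations. This proves the first claim.

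The second components of $f_1$, $f_2$ and of the elements of $\cZ$ have zero mean. Thus the term $\mu\Pi_0$ in \eqref{absD} does not affect the $\chi_k$, and its only effect is to add $\mu$ to $\sQ_{33}$. Let $\cQ^0$ be $\cQ$ without this term, and let $\cR(y,\psi)(u):=(y(-u),-\psi(-u))$. Then
\[
\cR\cQ^0(\omega,\mu)\cR=\cQ^0(-\omega,-\mu),\qquad \cR\cZ=\cZ,\qquad \cR f_1=-f_1,\quad\cR f_2=f_2,\quad\cR f_3=-f_3 ,
\]
and the parities follow.
\end{proof}

The main result of this section is the following expansion.

\begin{proposition}\label{prop:exp}
With $r:=|\omega|+|\mu|$,
\begin{equation}\label{exp}
\begin{aligned}
\sQ_{11}&=\mathsf e_1(\omega,\mu)+\cO(|g|r^2+r^4),&\quad \sQ_{12}&=\cO(|g|r+r^3),&\quad \sQ_{13}&=\cO(r^2),\\
\sQ_{22}&=g+\mathsf e_0(\omega,\mu)+\cO(|g|^2+r^4),& \sQ_{23}&=c\mu-\omega+\cO(|g|r+r^3),& \sQ_{33}&=\mu+\cO(r^2),
\end{aligned}
\end{equation}
where
\begin{align}
\mathsf e_1(\omega,\mu)&:=2(1+3c^{-4})\omega^2+8c\mu\omega+2c^2\mu^2=2(1+3c^{-4})\big((\omega+\tv\mu)^2+\sigma^2\mu^2\big),\label{e1}\\
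\mathsf e_0(\omega,\mu)&:=(2c^2-1)\mu^2-2(c^{-4}-1)\omega^2 .\label{e0}
\end{align}\end{proposition}

To prove it we need the first-order correctors at $g=0$. There $p=\zeta^{-2}$ and
\[
\cQ^0=\cB_0+\cT+\mu^2\diag(\rho,0),\qquad \cT:=\mu\cB_1-\omega\cW,\qquad
\cB_1:=\begin{bmatrix}D\rho+\rho D&c\\c&\sgn D\end{bmatrix}.
\]
Set
\[
h:=2(\zeta-1),\qquad q:=hp,\qquad h_\pm:=\tfrac12(h\pm\bar h),\qquad q_\pm:=\tfrac12(q\pm\bar q).
\]
The functions $h$ and $q$ have only positive frequencies, and $Dh=\zeta^2-1$.

\begin{lemma}[Correctors]\label{lem:corr}
Let $g=0$ and $\alpha:=c(c\mu+2\omega)/(1-c^4)$. The vectors
\[
f_1':=\begin{bmatrix}\alpha-\mu q_+\\ c\mu q_-+\omega h_-\end{bmatrix},\qquad
f_2':=\begin{bmatrix}\mu q_-\\ -c\mu q_++\omega h_+\end{bmatrix}
\]
satisfy
\begin{equation}\label{corr}
\cB_0f_1'+\cT f_1=0,\qquad \cB_0f_2'+\cT f_2=(0,c\mu-\omega).
\end{equation}
\end{lemma}

\begin{proof}
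We have $\zeta^{-2}(D+\mu)\zeta^2(p+\mu q)=\mu+\mu^2q$. By \eqref{fact},
\[
\big(\cA_\mu-c^2(D+\mu)\big)(p+\mu q)=-\mu c^2\rho\cosh\ell+\cO(\mu^2)=-\tfrac12\mu c^2(1+\rho^2)+\cO(\mu^2).
\]
The terms of order $\mu$, together with $p-(\sgn D)p=1$, give the first identity below. The second follows from it by applying $-\cR$:
\[
\cB_0\begin{bmatrix}q\\-cq\end{bmatrix}+\cB_1f_\oplus=\begin{bmatrix}-\frac{c^2}2(1+\rho^2)\\c\end{bmatrix},\qquad
\cB_0\begin{bmatrix}-\bar q\\-c\bar q\end{bmatrix}+\cB_1f_\ominus=\begin{bmatrix}\frac{c^2}2(1+\rho^2)\\c\end{bmatrix}.
\]
Next, $\rho^2p=\bar\zeta^2$ and $Dh=\zeta^2-1$ give
\[
\cW f_\oplus=\cB_0\begin{bmatrix}0\\\bar h\end{bmatrix}+\begin{bmatrix}-c\\1\end{bmatrix},\qquad
\cW f_\ominus=\cB_0\begin{bmatrix}0\\h\end{bmatrix}+\begin{bmatrix}c\\1\end{bmatrix}.
\]
The half sums of these two pairs of identities yield the equation for $f_2'$. The half differences, with $\cB_1f_3=(c,0)$ and $\cW f_3=(\rho^2,0)$, yield
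\[
\cB_0\big(f_1'-(\alpha,0)\big)+\cT f_1=\tfrac12c(c\mu+2\omega)\,(\rho^2-1,0).
\]
By \eqref{V0}, $\cB_0(\alpha,0)=(\alpha V,0)$ is the opposite of the right side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
At $r=0$, Lemma \ref{lem:transl} gives $\chi_1=\chi_3=0$ and $\chi_2=\cO(g)$. So all entries vanish there, except $\sQ_{22}=g\av{\rho^2p}+\cO(g^2)=g+\cO(g^2)$. By Lemma \ref{lem:sym}, it remains to compute, at $g=0$ and for real $(\omega,\mu)$, the linear parts of $\sQ_{12},\sQ_{23}$ and the quadratic parts of $\sQ_{11},\sQ_{22}$.

The linear parts are $(\cT f_1,f_2)=0$ and $(\cT f_2,f_3)=c\mu-\omega$, by \eqref{corr}.

The right sides in \eqref{corr} are orthogonal to $\cZ$. Hence, for $j=1,2$, the linear part $\chi_j'$ of $\chi_j$ differs from $f_j'$ by an element of $\ker\cB_0$. Moreover $(\cT\chi_j',f_j)=(\chi_j',\cT f_j)=-(\chi_j',\cB_0\chi_j')$. The quadratic part of $\sQ_{jj}$ is therefore
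\begin{equation}\label{quad}
\mu^2\av{\rho|y_j|^2}-(\cB_0f_j',f_j'),
\end{equation}
where $y_1=\frac12(\bar p-p)$ and $y_2=\frac12(\bar p+p)$. By \eqref{square},
\begin{align*}
(\cB_0f_1',f_1')&=\alpha^2\av V-2\alpha\mu\av{Vq_+}+\mu^2(L_0q_+,q_+)+\omega^2(|D|h_-,h_-),\\
(\cB_0f_2',f_2')&=\mu^2(L_0q_-,q_-)+\omega^2(|D|h_+,h_+).
\end{align*}
Put $t:=c^2$ and $\tk:=4(t^{-2}-1)$. In Appendix \ref{app:av} we show that
\begin{equation}\label{averages}
\begin{gathered}
\av{\rho|y_1|^2}=t^{-1}-t^3,\qquad \av{\rho|y_2|^2}=t^{-1}+t^3-1,\qquad (L_0q_\pm,q_\pm)=\mp\frac{(1-t^2)^2}t,\\
(|D|h_\pm,h_\pm)=\frac\tk2,\qquad \av V=-\frac{(1-t^2)\tk}{2t},\qquad \av{Vq_+}=-\frac{(1-t^2)\tk}2 .
\end{gathered}
\end{equation}
For $j=2$, the expression \eqref{quad} becomes $(2t-1)\mu^2-\frac12\tk\omega^2=\mathsf e_0$. For $j=1$ it becomes
\[
\frac{2(1-t^2)}t\mu^2+\frac2{t^2}(c\mu+2\omega)^2-\tk\Big(c\mu(c\mu+2\omega)+\frac{\omega^2}2\Big)=\mathsf e_1 .\qedhere
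\]
\end{proof}

\section{The Separated Eigenvalues}\label{sec:kato}

In this section we prove part (i) of Theorem \ref{thm:full}. By \eqref{exp},
\[
\det\sQ(\omega,0,0)=-2(1+3c^{-4})\omega^4+\cO(\omega^6),\qquad \det\sQ(\omega,0,g)=\cO(\omega^4).
\]
Fix a small $r_0>0$. By Rouch\'e's theorem and \eqref{mult}, for small $(\mu,g)$ the operator $\cL_{\mu,g}$ has exactly four eigenvalues in $|\lambda|<r_0$ and none on the boundary circle. For $\mu=0$ they all vanish. The associated Riesz projector
\[
P_{\mu,g}:=\frac1{2\pi\im}\oint_{|\omega|=r_0}(\omega\cW-\cB_{\mu,g})^{-1}\cW\,d\omega
\]
is bounded on $\cE$ and depends analytically on the parameters. Write $P=P_{\mu,g}$ and $P_0=P_{0,0}$. Kato's transformation \cite[I-\S4.6]{Ka}
\[
U_{\mu,g}:=\big(\mathrm{Id}-(P-P_0)^2\big)^{-1/2}\big[PP_0+(\mathrm{Id}-P)(\mathrm{Id}-P_0)\big]
\]
is close to the identity on $\cE$ and maps $\ker P_0$ onto $\ker P$.

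\begin{lemma}\label{lem:coercive}
For small $\mu,g\ge0$, the form $\cB_{\mu,g}$ is coercive on $\ker P_{\mu,g}$.
\end{lemma}

\begin{proof}
The operator $\cB_0P_0=\frac1{2\pi\im}\oint\omega\cW(\omega\cW-\cB_0)^{-1}\cW\,d\omega$ is Hermitian. Hence the range and the kernel of $P_0$ are $\cB_0$-orthogonal. The range contains $\ker\cB_0$. It also contains the vector $f_4$ obtained by setting $(\omega,\mu)=(1,0)$ in $f_1'$, because $\cB_0f_4=\cW f_1$ by \eqref{corr}. By \eqref{quad},
\[
(\cB_0f_4,f_4)=-\mathsf e_1(1,0)<0 .
\]
Since $n(\cB_0)=1$, the form $\cB_0$ is nonnegative on $\ker P_0$.

Suppose that it vanishes at $f\in\ker P_0$. By the Cauchy--Schwarz inequality, $f$ is $\cB_0$-orthogonal to $\ker P_0$, and hence to all of $\cE$. Thus $f\in\ker\cB_0\cap\ker P_0=\{0\}$. A strictly positive form that is a compact perturbation of a coercive one is coercive. So $\cB_0$ is coercive on $\ker P_0$, uniformly for $A\in\cI$ by continuity and compactness. The same is then true of the nearby form $U_{\mu,g}^*\cB_{\mu,g}U_{\mu,g}$.
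\end{proof}

If $\im\omega$ is an eigenvalue with $|\omega|>r_0$, its eigenvector $f$ belongs to $\ker P_{\mu,g}$. Then $0<(\cB_{\mu,g}f,f)=\omega(\cW f,f)$, and $\omega$ is real. This proves (i).

\section{Block-Decoupling}\label{sec:BD}

We now split $\sQ$ into the Benjamin--Feir block $\sQ_{11}$ and the long-wave block $(\sQ_{jk})_{j,k=2,3}$. Near the eigenvalues that come from one block, the other block is invertible and can be eliminated exactly. Throughout, $\mu>0$.

\subsection{The Benjamin--Feir Block}

Set $\omega=\mu x$, with $x$ in a small fixed disc centered at $x_0:=-\tv-\im\sigma$. The number $c-x_0$ has positive real and imaginary parts, so $(c-x)^2$ stays away from the real axis. By \eqref{exp}, the determinant of the long-wave block is
\[
\mathsf d:=\sQ_{22}\sQ_{33}-\sQ_{23}^2=\mu\big(g-\mu(c-x)^2+\cO((g+\mu)^2)\big).
\]
Hence $|\mathsf d|\ge C^{-1}\mu(g+\mu)$, whatever the ratio of $g\ge0$ to $\mu$. Again by \eqref{exp},
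\[
\mathsf n:=\sQ_{12}^2\sQ_{33}-2\sQ_{12}\sQ_{13}\sQ_{23}+\sQ_{13}^2\sQ_{22}=\cO\big(\mu^3(g+\mu^2)(g+\mu)\big).
\]
Since $\det\sQ=\sQ_{11}\mathsf d-\mathsf n$, we obtain
\[
\frac{\det\sQ}{\mu^2\mathsf d}=\mathsf e_1(x,1)+\cO(g+\mu^2).
\]
By \eqref{e1}, $x_0$ is a simple zero of $\mathsf e_1(\cdot,1)$. Rouch\'e's theorem gives a simple zero $x=x_0+\cO(g+\mu^2)$ of $\det\sQ$. Its conjugate is a zero too, by Lemma \ref{lem:sym}. As $\lambda=\im\mu x$, this proves part (ii) of Theorem \ref{thm:full}.

\subsection{The Long-Wave Block and Proof of the Main Results}

The form $\mathsf e_1$ is positive definite on $\R^2$. So $|\sQ_{11}|\ge C^{-1}r^2$ when $\omega\in[-r_0,r_0]$, provided $r_0$ was chosen small, and also when $\omega/\mu$ lies in a small complex disc around $c$. In these regions we set
\[
\tilde\sQ_{jk}:=\sQ_{jk}-\frac{\sQ_{1j}\sQ_{1k}}{\sQ_{11}}\quad(j,k=2,3),\qquad
\mathsf F:=\tilde\sQ_{23}^2-\tilde\sQ_{22}\tilde\sQ_{33}=-\frac{\det\sQ}{\sQ_{11}} .
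\]
The subtracted terms in $\tilde\sQ_{22}$, $\tilde\sQ_{23}$, $\tilde\sQ_{33}$ are $\cO(g^2+r^4)$, $\cO(|g|r+r^3)$ and $\cO(r^2)$ respectively. Thus the $\tilde\sQ_{jk}$ have the same expansions \eqref{exp} as the $\sQ_{jk}$. From \eqref{coeff} and \eqref{e0},
\begin{equation}\label{e0c}
\mathsf e_0(c+\xi,1)=\tau-2\tm\xi-\tm c^{-1}\xi^2 .
\end{equation}

\medskip\noindent{\bf The case $g\ge\Gamma\mu^2$.}
Here $g+\tau\mu^2\ge g/2$. At $\omega=c\mu$ we get
\[
\mathsf F=\cO(g^2\mu^2)-\mu(1+\cO(\mu))\big(g+\tau\mu^2+\cO(g^2)\big)<0 .
\]
At $\omega=\pm r_0$ and $\mu=g=0$ we have $\mathsf F=r_0^2+\cO(r_0^4)>0$, and this sign persists for small $(\mu,g)$. So $\mathsf F$ has two real zeros in $(-r_0,r_0)$. They are the two remaining zeros of $\det\sQ$, and the corresponding eigenvalues are purely imaginary.

\medskip\noindent{\bf The case $g\le\Gamma\mu^2$.}
We use the singular rescaling
\[
g=\gamma\mu^2,\qquad \omega=\mu(c+\xi),\qquad |\gamma|\le\Gamma+1,\quad|\xi|\ll1 .
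\]
By \eqref{exp}, the entries $\sQ_{11},\sQ_{12},\sQ_{13},\sQ_{22},\sQ_{23},\sQ_{33}$ are divisible by $\mu^2,\mu^3,\mu^2,\mu^2,\mu,\mu$ respectively. The quotients are analytic in $(\xi,\mu,\gamma,A)$, and the first one does not vanish. Therefore
\[
\tilde\sQ_{22}=\mu^2\big(\gamma+\mathsf e_0(c+\xi,1)+\cO(\mu^2)\big),\qquad
\tilde\sQ_{23}=-\mu\big(\xi+\cO(\mu^2)\big),\qquad
\tilde\sQ_{33}=\mu(1+\cO(\mu)),
\]
with analytic remainders. Using \eqref{e0c},
\begin{equation}\label{prep}
\frac{\mathsf F}{\mu\tilde\sQ_{33}}=\xi^2+2\tm\mu\xi-\mu(\gamma+\tau)+\cO\big(|\mu\xi^2|+|\mu^2\xi|+|\mu|^3\big).
\end{equation}
This function equals $\xi^2$ at $\mu=0$. By the Weierstrass preparation theorem it can be written as $(1+\cO(\mu))(\xi^2+2b_1\xi+b_0)$, where $b_0$ and $b_1$ are real analytic in $(\mu,\gamma,A)$ and vanish at $\mu=0$. Comparing values and first derivatives at $\xi=0$ with \eqref{prep} gives
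\[
b_0=-\mu(\gamma+\tau)(1+\cO(\mu))+\cO(\mu^3),\qquad b_1=\tm\mu+\cO(\mu^2).
\]
The two zeros are $\xi=-b_1\pm\sqrt{\mu\Delta}$, with the real analytic \emph{long-wave discriminant}
\[
\Delta:=\frac{b_1^2-b_0}\mu=(\gamma+\tau)(1+\cO(\mu))+\tm^2\mu+\cO(\mu^2).
\]
Since $\partial_\gamma\Delta=1+\cO(\mu)$, the implicit function theorem gives a real analytic $\gamma_*(\mu,A)$ with
\[
\Delta=(\gamma-\gamma_*)(1+\cO(\mu)),\qquad \gamma_*=-\tau-\tm^2\mu+\cO(\mu^2).
\]

\begin{proof}[Proof of Theorems \ref{thm:full} and \ref{thm:main}]
Parts (i) and (ii) of Theorem \ref{thm:full} were proved above. Put $g_*:=\mu^2\gamma_*$, which has the expansion \eqref{gstar}. If $g\le\Gamma\mu^2$, the two zeros just found are different from the Benjamin--Feir ones, and $\lambda=\im\mu(c+\xi)$ gives \eqref{l0g}. If $g\ge\Gamma\mu^2$, then $g>g_*$ and we showed that the pair is purely imaginary. This proves (iii).

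Theorem \ref{thm:main}(a) is the case $g=0$. For small $\mu>0$, the number $\gamma_*$ is negative if $\tau\ge0$, because $\tm\ne0$, and it is positive if $\tau<0$. Theorem \ref{thm:main}(b) follows from Lemma \ref{lem:count} and Proposition \ref{prop:index}.
\end{proof}

\section{Nonlinear Instability}

We prove Corollary \ref{cor:nl} by the interpolation argument of Friedlander, Strauss and Vishik \cite{FSV}. All functions in this section are real and $2\pi N$-periodic, and $\cE$ denotes $H^1\times H^{1/2}$ on this period.

\paragraph{The linear flow.}
System \eqref{lin} reads $w_t=\cL w$, where $\cL=JH$ and
\[
J=\rho^{-2}\begin{bmatrix}0&1\\-1&0\end{bmatrix},\qquad H=\begin{bmatrix}\cA&-c\partial_u\\c\partial_u&|D|\end{bmatrix}.
\]
The operator $J:\cE^*\supset H^{1/2}\times H^1\to\cE$ is anti-self-dual. The symmetric operator $H:\cE\to\cE^*$ is a compact perturbation of a coercive one. Under these conditions, Lin and Zeng \cite[Theorem 2.2]{LZ} prove that $\cL$ generates a strongly continuous group. They also prove that $\cE$ is the direct sum of a finite-dimensional invariant subspace and a closed invariant subspace on which the group grows at most polynomially.

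Let $\Lambda$ be the largest real part of an eigenvalue of $\cL$. Then $\|e^{t\cL}\|\le Ce^{5\Lambda t/4}$ for $t\ge0$, as soon as $\Lambda>0$. The eigenvalues of $\cL$ are those of $\cL_{j/N,g}$, $0\le j<N$. By Theorem \ref{thm:full}, $\Lambda>0$, and it is attained at some $j\neq0$.

Let $E$ be the real span of the real and imaginary parts of a corresponding Bloch mode. On $E$, the operators $e^{-\Lambda t}e^{t\cL}$ and their inverses are uniformly bounded. The operator $\mathsf Sw:=w(\cdot+2\pi)-w$ is injective on $E$, because $e^{\pm2\pi\im j/N}\ne1$. So we can choose $w_*\in E$ such that
\begin{equation}\label{lower}
\|e^{t\cL}w_*\|_\cE\le C_0e^{\Lambda t},\qquad \|\mathsf Se^{t\cL}w_*\|_{L^2}\ge2e^{\Lambda t}.
\end{equation}

\paragraph{The nonlinear terms.}
For small $y$, the boundary conditions express $(y_t,\phi_t)$ as smooth functions of $u,y,y_u,y_{uu}$ and of the trace of $\nabla\Phi$. This trace is an analytic map of $w$ from a neighborhood of $0$ in $H^4$ to $H^3$. The proof is the usual one for the Dirichlet--Neumann operator, cf.\ \cite{La}. One pulls the Laplace equation back to the steady domain by a diffeomorphism that is affine in $y$ and equals the identity outside a collar of the embedded surface. The coefficients are then analytic in $y$, and the equation is solved by a Neumann series.

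Hence $w_t=\cL w+\mathcal N(w)$, and for small $\|w\|_{H^4}$
\[
\|\mathcal N(w)\|_\cE\le C\|w\|_{H^4}^2\le C\|w\|_{L^2}^{3/2}\|w\|_{H^{16}}^{1/2}.
\]

\begin{proof}[Proof of Corollary \ref{cor:nl}]
Let $w$ be as in the statement. Consider the maximal interval $[0,T']\subset[0,T]$ on which $\|w(t)\|_\cE\le2C_0\delta e^{\Lambda t}$. There $\|w\|_{H^4}\le C\varepsilon^{3/4}M^{1/4}$, which is small if $\varepsilon$ is small in terms of $M$. Duhamel's formula gives
\[
\|w(t)-\delta e^{t\cL}w_*\|_\cE\le C_M\int_0^te^{5\Lambda(t-t')/4}\big(\delta e^{\Lambda t'}\big)^{3/2}dt'\le C_M'\big(\delta e^{\Lambda t}\big)^{3/2}.
\]
If $C_M'\varepsilon^{1/2}<C_0$, this improves the assumed bound, and so $T'=T$. By \eqref{lower}, $\|\mathsf Sw(T)\|_{L^2}\ge2\varepsilon-2C_M'\varepsilon^{3/2}\ge\varepsilon$ for small $\varepsilon$.
\end{proof}

\appendix

\section{Crapper waves with gravity}\label{app:waves}

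We prove Proposition \ref{prop:waves}. Regard the left side of \eqref{steady} as a function of $(A,g)$, of $\beta\in\R$, and of an even $\ell\in H^4$ with zero mean. It is analytic, with values in the even functions of $H^3$. At a Crapper wave its differential in $(\ell,\beta)$ is
\[
(\dot\ell,\dot\beta)\mapsto\cM\dot\ell-\rho\dot\beta,
\]
which is Fredholm of index zero. Suppose that $\cM\dot\ell=\rho\dot\beta$.

Since $\ell(u+\pi)=-\ell(u)$, the operator $\cM$ commutes with the shift by $\pi$. The $\pi$-periodic part of $\rho$ is $\cosh\ell=-c^{-2}\cM1$. So the $\pi$-periodic part $\dot\ell_0$ of $\dot\ell$ satisfies $\cM(\dot\ell_0+c^{-2}\dot\beta)=0$. By Lemma \ref{lem:M}, $\cM$ has no even kernel. Hence $\dot\ell_0=-c^{-2}\dot\beta$, and taking the mean gives $\dot\beta=0$. Then $\dot\ell=0$ as well.

The analytic implicit function theorem, with its local uniqueness, gives the family over $\cI$. Smoothness of $\ell$ follows by bootstrapping in \eqref{steady}. \qed

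\section{Computation of the averages}\label{app:av}

We prove \eqref{averages}. We have $\bar\zeta^{\pm1}=1+2\sum_{n\ge1}(\pm\bar s)^n$ and $\bar\zeta^{\pm2}=1+4\sum_{n\ge1}n(\pm\bar s)^n$. Moreover $\av{s^n\bar s^m}=A^{2n}\delta_{nm}$. The map $s\mapsto\zeta$ sends $0$ to $1$ and $\pm A^2$ to $t^{\mp1}$, and $s\partial_s=\frac12(\zeta^2-1)\partial_\zeta$. Therefore, for any Laurent polynomial $F=F(\zeta)$,
\begin{equation}\label{rule}
\av F=F(1),\qquad \av{F\bar\zeta^{\pm1}}=2F(t^{\mp1})-F(1),\qquad \av{F\bar\zeta^{\pm2}}=F(1)+2(t^{\mp2}-1)F'(t^{\mp1}).
\end{equation}
This gives
\begin{gather*}
\av{\rho|p|^2}=\av{\zeta^{-1}\bar\zeta^{-1}}=2t^{-1}-1,\qquad \av{\rho p^2}=\av{\zeta^{-3}\bar\zeta}=2t^3-1,\qquad \av{\rho^2}=1+\tk/t,\\
\av q=0,\qquad \av{\rho^2q}=\av{h\bar\zeta^2}=\tk,\qquad (|D|h,h)=\av{(\zeta^2-1)\bar h}=\tk .
\end{gather*}
Together with \eqref{V0}, these yield all of \eqref{averages} except the terms with $L_0$.

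For those, note that $Cq=1-p$ and $\rho D(1-p)=\bar\zeta(1-p)$. By Lemma \ref{lem:fact},
\[
L_0q=(1-p)\Big(\bar\zeta-\frac t2-\frac t2\rho^2\Big).
\]
We apply \eqref{rule} to each of the three terms, using $q=2(\zeta^{-1}-\zeta^{-2})$:
\begin{align*}
\av{\bar q\,L_0q}&=2\av{(1-p)(1-\bar\zeta^{-1})}-\tfrac t2\av{(1-p)\bar q}-\tfrac t2\av{(\zeta^2-1)\bar h}\\
&=(1-t^2)\Big(\frac4{t^2}-\Big(\frac4{t^2}-\frac2t\Big)-\frac2t\Big)=0,\\
\av{q\,L_0q}&=\av{(1-p)q\bar\zeta}-\tfrac t2\av{(1-p)q}-\tfrac t2\av{(1-p)h\bar\zeta^2}\\
&=(1-t^2)\Big(4t(1-t)-0-\frac2t(1+t^2-2t^3)\Big)=-\frac{2(1-t^2)^2}t .
\end{align*}
The operator $L_0$ is real and symmetric, so $(L_0q_\pm,q_\pm)=\frac12\big(\av{\bar qL_0q}\pm\av{qL_0q}\big)=\mp(1-t^2)^2/t$. \qed

\end{document}
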